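\documentclass[12pt]{article}
\usepackage{latexsym,a4wide,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\ebox}{\hfill $\Box$\par\medskip}
\newcommand{\pr}{\noindent{\bf Proof.}\ }
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Asymptotically attaining the Moore bound\\ for every diameter by Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The order of a graph of maximum degree $d$ and diameter $k$ is at most the Moore bound $M(d,k)$, which is asymptotic to $d^k$ for fixed $k$ and $d\to\infty$. Cames van Batenburg and Korsky (2026) showed that this bound is asymptotically tight for every $k$. For Cayley graphs, tightness has been known only for $k=2$ (\v Siagiov\'a and \v Sir\'a\v n) and $k=3$ (Bachrat\'y, \v Siagiov\'a and \v Sir\'a\v n), and only along exponentially sparse sequences of degrees.

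We prove that for every $k\ge 2$ and every sufficiently large $d$ there is a Cayley graph of degree $d$, diameter $k$ and order $d^k-O(d^{k-1/(4k^2)})$. This settles the asymptotic degree-diameter problem for Cayley graphs of any fixed diameter. The groups are nilpotent: they are direct products of a unitriangular group, acting regularly on a set of flags, with an elementary abelian group. We also show that for every $\varepsilon>0$, every $d\ge d_0(\varepsilon)$ and all $k\ge 2$ there are Cayley graphs of degree $d$, diameter at most $k$ and order at least $((1-\varepsilon)d)^k$.

\vskip 3mm
\noindent {\em Keywords:} Degree; Diameter; Moore bound; Cayley graph; Flag; Unitriangular group; Wreath product.
\end{abstract}

\section{Introduction}\label{intro}

A graph of maximum degree $d$ and diameter at most $k$ has no more than $M(d,k)=1+d+d(d-1)+\ldots+d(d-1)^{k-1}$ vertices. The degree-diameter problem, surveyed in \cite{MS}, asks how close the largest order $n(d,k)$ of such a graph comes to this Moore bound. For a long time the equality $\limsup_{d\to\infty} n(d,k)/M(d,k)=1$ was known only for $k\in\{2,3,5\}$, where it follows from the existence of generalised polygons with a polarity \cite{De}. Recently Cames van Batenburg and Korsky \cite{CK} proved that $n(d,k)/M(d,k)\to 1$ for every fixed $k$, as conjectured by Bollob\'as. The vertices of their graphs are partial flags in a vector space of dimension $2k+1$. The general linear group is transitive on these flags, but with large stabilisers.
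\smallskip

Much less has been known about the largest order $Cay(d,k)$ of a {\sl Cayley} graph of degree $d$ and diameter at most $k$. \v Siagiov\'a and \v Sir\'a\v n \cite{SS} found Cayley graphs of diameter $2$ and order $d^2-O(d^{1.5})$. Bachrat\'y, \v Siagiov\'a and \v Sir\'a\v n \cite{BSS} used generalised quadrangles to obtain diameter $3$ and order $d^3-O(d^{2.5})$, and showed that their method fails for diameter $5$. Thus $\limsup_{d\to\infty}Cay(d,k)/M(d,k)=1$ for $k=2,3$, and to our knowledge this has not been proved for any larger $k$.
\smallskip

Both of these constructions need $d$ to be close to a power of $2$, so the limit inferior has remained undetermined even for $k=2,3$. The best lower bounds on $\liminf_{d\to\infty}Cay(d,k)/M(d,k)$ that we are aware of are $0.684$ for $k=2$, due to Abas \cite{Ab}, and $1/4$, $60/5^4$ and $60/4^5$ for $k=3$, $4$ and $5$, due to Erskine and Tuite \cite{ET}. For general $k$ one has the bound $k\cdot 3^{-k}$ of \cite{M+}, doubled for odd $k$ in \cite{ET}. Bevan \cite{Be} gained a factor exponential in $k$ for large $k$ and infinitely many $d$.
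\smallskip

In this paper we remove the restrictions on both the diameter and the degree. We prove (Theorem \ref{main}) that for every fixed $k\ge 2$ and {\sl all} sufficiently large $d$,
\[ Cay(d,k)\ge d^k-O\big(d^{\,k-1/(4k^2)}\big),\qquad\mbox{so that}\qquad \lim_{d\to\infty}\frac{Cay(d,k)}{M(d,k)}=1 . \]
For $k=2,3$ we obtain better error terms, again for all large $d$ (Theorem \ref{small}). We then let the diameter vary and show that $Cay(d,k)^{1/k}/d\to 1$ as $d\to\infty$, uniformly in $k$ (Theorem \ref{uniform}).
\smallskip

Our starting point is the flag graph of \cite{CK}. As in \cite{BS,BSS}, we restrict attention to a regular orbit of a group $K$ of automorphisms, and we must then compensate for the walks that leave the orbit. In \cite{BSS} this is done inside $K$, with the help of cyclic vertex stabilisers. The main new step here is to do it in $K\times\Z_p^k$ for a large prime $p$. In this group it is enough to know that the lost walks are {\sl few}, and nothing about their structure is needed. The freedom in the choice of $p$ also gives all degrees. Attaching a one-parameter family of vectors to each generator of a smaller group is a device found, for semidirect products, in \cite{Ab,ET}, and so is the use of primes in short intervals.
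\smallskip

Section \ref{flags} describes the flag graph and the regular orbit, and in Section \ref{walks} we count the lost walks. Section \ref{product} contains the direct product construction. We apply it to fixed diameters in Section \ref{fixed} and treat unbounded diameters in Section \ref{unbounded}. The last section records two consequences and the limits of our results.

\section{Flags, heights and a regular orbit}\label{flags}

For a finite group $G$ and an inverse-closed set $S\subseteq G\setminus\{1\}$, the Cayley graph $C(G,S)$ has vertex set $G$, with $g$ adjacent to $gs$ for $s\in S$. For $X\subseteq G$ we write $X^\ell$ for the set of products of exactly $\ell$ elements of $X$. Constants implied by the $O$- and $\Theta$-notation may depend on $k$. Walks may repeat vertices and edges.
\smallskip

Let $k\ge 2$ and $N=2k+1$, let $q$ be a power of $2$, and let $V=GF(q)^N$ with standard basis $e_1,\ldots,e_N$. A {\em complete flag} is a chain of subspaces $0=X_0<X_1<\ldots<X_N=V$ with $\dim X_i=i$. Its two parts $(X_2,X_4,\ldots,X_{2k})$ and $(X_1,X_3,\ldots,X_{2k-1})$ are an {\em even flag} and an {\em odd flag}. Let $\Gamma$ be the bipartite graph whose vertices are the even and the odd flags and whose edges are the complete flags, each joining its two parts. A vertex omits $k$ of the dimensions $1,\ldots,2k$, and the omitted subspaces can be chosen independently, each in $q+1$ ways. Hence $\Gamma$ is regular of degree $(q+1)^k$.
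\smallskip

The following property is due to Cames van Batenburg and Korsky \cite[Lemma 2.1 and Proposition 3.1]{CK}, whose argument we recall.

\begin{lem}\label{route}
Any two even flags are joined in $\Gamma$ by a walk of length exactly $2k$.
\end{lem}

\pr Extend the two even flags to complete flags $c_0$ and $c_N$. Any two complete flags consist of the spans of the initial segments of two orderings of one basis \cite[Section 4.3]{AB}. Odd-even transposition sorting \cite{ACG} transforms the first ordering into the second in $N$ rounds, where round $t$ swaps the entries in some of the pairs of positions $(i,i+1)$ with $i\equiv t \pmod 2$. Such a swap affects only the subspace of dimension $i$. We thus get complete flags $c_0,c_1,\ldots,c_N$ in which $c_{t-1}$ and $c_t$ share their even part for odd $t$ and their odd part for even $t$. The edges $c_1,\ldots,c_{2k}$ form the required walk. \ebox

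We next measure how far a flag is from being in general position with respect to the standard basis, using the usual decomposition into Schubert cells. The {\em leading index} of a non-zero vector is the position of its last non-zero coordinate. For a subspace $X$ let $J(X)$ be the set of leading indices of its non-zero vectors; by Gaussian elimination, $|J(X)|=\dim X$. A complete flag $c=(X_i)$ determines a permutation $w=w_c$ of $\{1,\ldots,N\}$ by $J(X_i)\setminus J(X_{i-1})=\{w(i)\}$. We define the {\em height} of $c$ by
\[ h(c)=|\{(i,j);\ i<j,\ w(i)<w(j)\}| , \]
and the height $h(x)$ of a vertex $x$ of $\Gamma$ as the least height of an edge incident with $x$.

\begin{lem}\label{height}
{\rm (i)} The edges at a vertex $x$ have heights $h(x)+a$ with $0\le a\le k$, and exactly $\binom{k}{a}q^{k-a}$ of them have height $h(x)+a$.

{\rm (ii)} If an edge $c$ with ends $x,y$ has $h(c)>0$, then $(h(c)-h(x))+(h(c)-h(y))\ge 1$.
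\end{lem}

\pr Let $i$ be a dimension omitted by $x$. Then $x$ determines $X_{i-1}$ and $X_{i+1}$. Write $J(X_{i+1})\setminus J(X_{i-1})=\{\alpha,\beta\}$ with $\alpha<\beta$, and take $v_\alpha,v_\beta\in X_{i+1}$ with these leading indices. The possible spaces $X_i$ are $X_{i-1}+\langle v_\alpha\rangle$, for which $(w(i),w(i+1))=(\alpha,\beta)$, and the $q$ spaces $X_{i-1}+\langle v_\beta+tv_\alpha\rangle$, for which $(w(i),w(i+1))=(\beta,\alpha)$. The $k$ pairs $\{i,i+1\}$ are disjoint, and interchanging two adjacent values of $w$ changes the height by exactly one. Therefore, for every edge $c$ at $x$, the difference $h(c)-h(x)$ is the number of dimensions $i$ omitted by $x$ for which $w_c(i)<w_c(i+1)$. This proves (i).

Each $i\in\{1,\ldots,2k\}$ is omitted by exactly one end of $c$. The sum in (ii) is thus the number of all $i$ with $w_c(i)<w_c(i+1)$. It vanishes only if $w_c$ is decreasing, that is, only if $h(c)=0$. \ebox

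Let $\Omega$ be the set of even flags of height $0$. By the proof of Lemma \ref{height}, an even flag lies in $\Omega$ if and only if $J(X_{2i})=\{N-2i+1,\ldots,N\}$ for $1\le i\le k$. An example is the flag $u$ with $X_{2i}=\langle e_{N-2i+1},\ldots,e_N\rangle$, which we fix from now on.
\smallskip

Divide the indices into the blocks $\{1\},\{2,3\},\ldots,\{2k,2k+1\}$. Let $K(q)$ be the group of block upper triangular matrices whose diagonal blocks are identity matrices. In other words, $g\in K(q)$ if and only if each $ge_j-e_j$ is a combination of basis vectors from blocks preceding that of $j$. There are $\binom{N}{2}-k=2k^2$ free entries, so $|K(q)|=q^{2k^2}$.

\begin{lem}\label{regular}
The group $K(q)$ acts on $\Gamma$ by automorphisms, and $\Omega$ is a regular orbit.
\end{lem}

\pr Elements of $K(q)$ preserve inclusions and leading indices, and hence also heights. Let $x=(X_{2i})\in\Omega$. The projection of $X_{2i}$ onto the last $2i$ coordinates is a bijection. If $g\in K(q)$ satisfies $gu=x$ and $j$ lies in the $i$-th block from the end, $1\le i\le k$, then $ge_j$ must be the unique vector of $X_{2i}$ agreeing with $e_j$ in the last $2i$ coordinates. Conversely, these vectors together with $ge_1=e_1$ define an element $g\in K(q)$ with $gu=x$. \ebox

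\section{Walks leaving the regular orbit}\label{walks}

A walk between two vertices of $\Omega$ given by Lemma \ref{route} may pass through even flags outside $\Omega$. We will cut it at its returns to $\Omega$ and show that there are few possibilities for the longer pieces. The following notion records the outcome.
\smallskip

Let $K$ be a finite group and let $D\ge m\ge 1$ be integers. A sequence $(E_1,\ldots,E_k)$ of subsets of $K$ is a {\em $(D,m)$-cover} of $K$ if
\begin{itemize}
\item[(a)] $E_1$ is inverse-closed and $|E_1|\le D$;
\item[(b)] $|E_\ell|\le m^\ell$ for $2\le \ell\le k$; and
\item[(c)] every $g\in K$ can be written as $g=g_1\cdots g_r$ with $g_i\in E_{\ell_i}$ and $\ell_1+\ldots+\ell_r=k$.
\end{itemize}
An expression as in (c), including the choice of the $\ell_i$, will be called a {\em factorisation} of $g$, and $\ell_i$ is the {\em weight} of the factor $g_i$. The sets $E_\ell$ may overlap and may contain the identity.

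\begin{prop}\label{cover}
Let $D=(q+1)^{2k}$ and $m=\lceil 4^kq^{2k-1/2}\rceil$, with $q$ large enough that $m\le D$. Then $K(q)$ has a $(D,m)$-cover $(E_1,\ldots,E_k)$ such that some involution of $K(q)$ lies outside $E_1$.
\end{prop}

\pr For $1\le\ell\le k$ let $E_\ell$ be the set of all $g\in K(q)$ for which $\Gamma$ contains a walk
\begin{equation}\label{exc}
u=x_0,\ x_1,\ \ldots,\ x_{2\ell}=gu\qquad\mbox{with}\quad x_2,x_4,\ldots,x_{2\ell-2}\notin\Omega .
\end{equation}
In particular, $g\in E_1$ if and only if $u$ and $gu$ have a common neighbour, which gives (a).
\smallskip

For (c), join $u$ to $gu$ by a walk of length $2k$. By Lemma \ref{regular}, its successive terms lying in $\Omega$ are $\gamma_0u,\gamma_1u,\ldots,\gamma_ru$ with $\gamma_i\in K(q)$, $\gamma_0=1$ and $\gamma_r=g$. Let $2\ell_i$ be the length of the piece from $\gamma_{i-1}u$ to $\gamma_iu$. Applying $\gamma_{i-1}^{-1}$ to this piece shows that $g_i=\gamma_{i-1}^{-1}\gamma_i$ lies in $E_{\ell_i}$, and $g=g_1\cdots g_r$.
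\smallskip

For (b), let $\ell\ge 2$ and consider a walk (\ref{exc}). Let $c_i$ be the edge $x_{i-1}x_i$, and put $a_i=h(c_i)-h(x_{i-1})\ge 0$ and $b_i=h(c_i)-h(x_i)\ge 0$. Both ends of the walk have height $0$, so $\sum a_i=\sum b_i$. Each of $c_2,\ldots,c_{2\ell-1}$ is incident with an even flag outside $\Omega$ and hence has positive height. By Lemma \ref{height}(ii) we have $a_i+b_i\ge 1$ for these $2\ell-2$ values of $i$, and consequently
\[ a_1+\ldots+a_{2\ell}\ge \ell-1 . \]
By Lemma \ref{height}(i), the number of walks starting at $u$ with a prescribed sequence $(a_1,\ldots,a_{2\ell})$ is $\prod_i\binom{k}{a_i}q^{k-a_i}$. The products $\prod_i\binom{k}{a_i}$ sum to $2^{2k\ell}$ over all sequences. Since the walk determines $g$, and $\ell-1\ge\ell/2$, we obtain
\[ |E_\ell|\le 2^{2k\ell}q^{2k\ell-(\ell-1)}\le \big(4^kq^{2k-1/2}\big)^\ell\le m^\ell . \]

Finally, let $\tau\in K(q)$ send $e_N$ to $e_N+e_1$ and fix the other basis vectors. As $q$ is even, $\tau$ is an involution. If $u$ and $\tau u$ had a common neighbour, its $3$-dimensional member would contain $e_N+e_1$ and lie in $\langle e_{N-3},\ldots,e_N\rangle$. This is impossible because $N\ge 5$, so $\tau\notin E_1$. \ebox

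\section{Direct products with an elementary abelian group}\label{product}

In this section $K$ is an arbitrary finite group, $p$ is a prime and $G=K\times\Z_p^k$. We regard $\Z_p^k$ as a vector space. A set $E\subseteq K$ of size $m^\ell$ need not lie in a product of $\ell$ sets of size about $m$. Our first observation is that the corresponding statement for $E\times W$ does hold when $W$ is a large subspace: one factor can carry the whole of $E$ and, in exchange, a smaller share of $W$.

\begin{lem}\label{split}
Let $m\ge 1$ and $2\le \ell\le k$ be integers with $p\ge m^{\ell-1}$. Let $E\subseteq K$ with $|E|\le m^\ell$, and let $W$ be an $\ell$-dimensional subspace of $\Z_p^k$. Then there is a set $Y=Y(E,W)\subseteq G$ such that $E\times W\subseteq Y^\ell$, $|Y|\le(\ell+1)mp$, and $Y$ contains no element $(g,0)$ with $g\ne 1$.
\end{lem}

\pr Take a basis $f_1,\ldots,f_\ell$ of $W$. With $a$ ranging over integers, let
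\begin{align*}
Y_1&=E\times\{am^{\ell-1}f_1+f_2;\ 0\le a<p/m^{\ell-1}\},\\
Y_i&=\{1\}\times\{am^{i-2}f_1+bf_i;\ 0\le a<m,\ b\in\Z_p\}\qquad (2\le i\le\ell).
\end{align*}
Then $|Y_1|\le m^\ell(p/m^{\ell-1}+1)\le 2mp$, and $|Y_i|\le mp$ for $i\ge 2$. Every integer in $\{0,\ldots,p-1\}$ has the form $a_1m^{\ell-1}+\sum_{i=2}^{\ell}a_im^{i-2}$ with $0\le a_1<p/m^{\ell-1}$ and $0\le a_i<m$ for $i\ge 2$. Thus the parameters $a$ can produce any coefficient of $f_1$, and the parameters $b$ can produce any coefficients of $f_2,\ldots,f_\ell$. Hence $E\times W=Y_1Y_2\cdots Y_\ell$. The second component of an element of $Y_1$ is never zero, so $Y=Y_1\cup\ldots\cup Y_\ell$ has all the required properties. \ebox

To reach a prescribed degree we use a standard padding argument, cf.\ \cite{ET}.

\begin{lem}\label{pad}
Let $T$ be an inverse-closed subset of a finite group $H$ such that every element of $H$ is a product of at most $k$ elements of $T$, and let $\tau\in H\setminus T$ be an involution. If $|T|\le d<|H|$, then $H$ has a Cayley graph of degree $d$ and diameter at most $k$.
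\end{lem}

\pr Add sets $\{g,g^{-1}\}$ with $g\notin\{1,\tau\}$ to $T\setminus\{1\}$, one at a time, until the size is $d-1$ or $d$. In the first case add $\tau$ as well. \ebox

We can now convert a cover into a Cayley graph of diameter at most $k$.

\begin{prop}\label{lift}
Let $(E_1,\ldots,E_k)$ be a $(D,m)$-cover of $K$ such that some involution of $K$ lies outside $E_1$. Suppose that
\begin{equation}\label{cond}
k^22^kD^{k-1}\le m^k\qquad\mbox{and}\qquad p\ge\max\{D,m^{k-1}\} .
\end{equation}
Then $G=K\times\Z_p^k$ has a Cayley graph of degree $d$ and diameter at most $k$ for every $d$ with $(D+2k^3m)p\le d<|G|$.
\end{prop}

\pr Since $p\ge D$, there is a labelling $\lambda:E_1\to\Z_p$ such that $\lambda(s)=\lambda(t)$ if and only if $t\in\{s,s^{-1}\}$. Let $L_s$ be the subspace of $\Z_p^k$ spanned by $(1,\lambda(s),\ldots,\lambda(s)^{k-1})$. The set
\[ T_0=\{(s,z);\ s\in E_1,\ z\in L_s\} \]
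is inverse-closed and has at most $Dp$ elements.
\smallskip

Let $E_0$ be the set of elements of $K$ having a factorisation in which two factors of weight $1$ have the same label. There are at most $2^{k-1}$ choices for the sequence of weights and at most $\binom{k}{2}$ for the positions of these two factors. The first of the two leaves at most two possibilities for the second. As $|E_\ell|\le D^\ell$ for $1\le\ell\le k$, it follows that $|E_0|\le k^22^kD^{k-1}\le m^k$.
\smallskip

For an interval $I\subseteq\{1,\ldots,k\}$ let $W_I$ be the subspace of vectors of $\Z_p^k$ supported on $I$. Using Lemma \ref{split}, let $T$ be the union of $T_0$, the set $Y(E_0,\Z_p^k)$, the $\binom{k}{2}$ sets $Y(E_{|I|},W_I)$ with $|I|\ge 2$, and the inverses of all these sets. Then
\[ |T|\le Dp+2\Big(\binom{k}{2}+1\Big)(k+1)mp\le (D+2k^3m)p . \]

We claim that every $(g,z)\in G$ lies in $T^k$. If $g\in E_0$, this holds because $T$ contains $Y(E_0,\Z_p^k)$. Otherwise take a factorisation $g=g_1\cdots g_r$ with weights $\ell_1,\ldots,\ell_r$, and let $j$ be the number of factors of weight $1$. Their labels are distinct. By the non-singularity of the $j\times j$ Vandermonde matrix, the sum of the $j$ corresponding spaces $L_{g_i}$ projects onto the first $j$ coordinates. The other weights add up to $k-j$, so we may partition $\{j+1,\ldots,k\}$ into intervals $I_i$ of size $\ell_i$, one for each $i$ with $\ell_i\ge 2$. Then
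\[ \Z_p^k=\sum_{\ell_i=1}L_{g_i}+\sum_{\ell_i\ge 2}W_{I_i} . \]
Write $z=z_1+\ldots+z_r$ accordingly. If $\ell_i=1$, then $(g_i,z_i)\in T_0$. If $\ell_i\ge 2$, then $(g_i,z_i)\in E_{\ell_i}\times W_{I_i}\subseteq T^{\ell_i}$. Hence $(g,z)=(g_1,z_1)\cdots(g_r,z_r)\in T^k$, as claimed.
\smallskip

If $\tau\in K\setminus E_1$ is an involution, then $(\tau,0)\notin T$ by the last assertion of Lemma \ref{split}. Lemma \ref{pad} now completes the proof. \ebox

\section{Large Cayley graphs of fixed diameter and any large degree}\label{fixed}

It remains to choose the parameters. By a theorem of Baker, Harman and Pintz \cite{BHP}, the interval $[\xi-\xi^{0.525},\xi]$ contains a prime for every sufficiently large $\xi$. Given $d$, $D$ and $m$, we will always take $p$ to be the largest prime not exceeding $\xi=d/(D+2k^3m)$. Then $(D+2k^3m)p\le d$. Moreover, if $2k^3m\le D$ and $d/D$ is sufficiently large, then
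\begin{equation}\label{prime}
p\ge \frac{d}{4D}\qquad\mbox{and}\qquad p=\frac{d}{D}\Big(1-O\big(m/D+(D/d)^{0.475}\big)\Big).
\end{equation}

\begin{thm}\label{main}
Let $k\ge 2$. For every sufficiently large $d$ there is a Cayley graph of degree $d$, diameter $k$ and order $d^k-O(d^{\,k-1/(4k^2)})$. Its group is the direct product of a non-trivial $2$-group and an elementary abelian group.
\end{thm}

\pr Let $q$ be the largest power of $2$ with $4(q+1)^{2k^2}\le d$, so that $q=\Theta(d^{1/(2k^2)})$. Take the $(D,m)$-cover of $K(q)$ from Proposition \ref{cover}. We have $m/D=O(q^{-1/2})$ and $d\ge 4D^k$, so (\ref{prime}) applies for large $d$.

Since $m^k\ge q^{2k^2-k/2}$ and $D^{k-1}=O(q^{2k^2-2k})$, the first condition in (\ref{cond}) holds for large $d$. The second holds because $p\ge d/(4D)\ge D^{k-1}$. Further, $D/d\le 1/D\le q^{-4}$ and $D=q^{2k}(1+O(q^{-1}))$, so (\ref{prime}) gives $p=dq^{-2k}(1-O(q^{-1/2}))$. The group $G=K(q)\times\Z_p^k$ therefore has order
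\[ q^{2k^2}p^k=d^k\big(1-O(q^{-1/2})\big)=d^k-O\big(d^{\,k-1/(4k^2)}\big) . \]
For large $d$ this exceeds $M(d,k-1)$, and in particular it exceeds $d$. Proposition \ref{lift} gives a Cayley graph for $G$ of degree $d$ and diameter at most $k$, and by the Moore bound the diameter is exactly $k$. \ebox

\begin{cor}\label{limit}
For every $k\ge 2$ we have $\lim_{d\to\infty}Cay(d,k)/M(d,k)=1$. \hfill $\Box$
\end{cor}

For diameters $2$ and $3$ we may apply Proposition \ref{lift} to the smaller groups used in \cite{SS} and \cite{BSS}, which improves the error terms.

\begin{thm}\label{small}
For all sufficiently large $d$ we have
\[ Cay(d,2)\ge d^2-O(d^{1.7625})\qquad\mbox{and}\qquad Cay(d,3)\ge d^3-O(d^{20/7}) . \]
\end{thm}

\pr For $k=2$ let $q$ be the largest power of $2$ with $4q^2\le d$. Let $K$ be the group of the $q(q-1)$ maps $x\mapsto \alpha x+\beta$ of $GF(q)$ with $\alpha\ne 0$, and let $E_1$ consist of the maps $s_a(x)=a^2x+a$ for $a\ne 0$. Then $s_a(s_b(x))=c^2x+a(c+1)$, where $c=ab$. So $E_1$ is inverse-closed, and $E_1^2$ contains all maps with $\alpha\ne 1$ and $\beta\ne 0$. The set $E_2=K\setminus E_1^2$ thus has fewer than $2q$ elements, and $(E_1,E_2)$ is a $(D,m)$-cover for $D=q$ and $m=\lceil 4\sqrt q\,\rceil$. The involutions $x\mapsto x+\beta$ with $\beta\ne 0,1$ lie outside $E_1$. By (\ref{prime}) we have $p\ge q$, so (\ref{cond}) holds. Proposition \ref{lift} gives a Cayley graph of order $q(q-1)p^2=d^2(1-O(q^{-0.475}))$, where $q=\Theta(d^{1/2})$.
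\smallskip

For $k=3$ let $q$ be the largest odd power of $2$ with $144q^{7/3}\le d$. By \cite[Lemma 1]{BSS} there is a group $K$ of order $q^2(q-1)$ with a Cayley graph $C(K,S)$ of degree $q-1$ which is a subgraph of the polarity graph of the generalised quadrangle $W(q)$. In the notation of that paper $S$ consists of matrices $M(r;a,b)$ with $b=1$, so the involutions $M(1;0,b)$ with $b\ne 0,1$ lie outside $S$.

Let $\pi$ be the polarity. A non-backtracking walk $v_0v_1v_2v_3$ in the polarity graph gives a path $v_0,\pi(v_1),v_2,\pi(v_3)$ in the incidence graph of $W(q)$, which has girth $8$. Such a walk is therefore determined by its ends, and $|S^3|\ge(q-1)(q-2)^2$. Hence $|K\setminus S^3|\le 4q^2$, and $(S,\emptyset,K\setminus S^3)$ is a $(D,m)$-cover for $D=q$ and $m=\lceil 5q^{2/3}\rceil$. By (\ref{prime}) we have $p\ge 36q^{4/3}\ge m^2$, so (\ref{cond}) holds. Proposition \ref{lift} gives a Cayley graph of order $q^2(q-1)p^3=d^3(1-O(q^{-1/3}))$, where $q=\Theta(d^{3/7})$. \ebox

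\section{Large Cayley graphs of unbounded diameter}\label{unbounded}

In Theorem \ref{main} the degree has to be large in terms of the diameter. We now derive a bound free of this restriction. We use a cyclic group permuting the factors of a direct power, an idea familiar from \cite{M+,Be,ET}. Theorem \ref{main} allows us to spend many steps in each factor with almost no loss, so that the generators moving between the factors can be few.

\begin{thm}\label{uniform}
For every $\varepsilon\in(0,1)$ there is a $d_0$ such that $Cay(d,k)\ge((1-\varepsilon)d)^k$ for all $d\ge d_0$ and all $k\ge 2$.
\end{thm}

\pr Fix an integer $b\ge 10$ with $(1-2/b)(4b^2)^{-2/b}\ge 1-\varepsilon$. Theorem \ref{main} deals with the finitely many $k<b^2$. Let $k\ge b^2$ and write $k=rb+j$ with $0\le j<b$; then $r\ge b$ and $r+j\le 2k/b$.

Put $m=\lfloor d/b^2\rfloor$ and $\delta=d-2bm\ge(1-2/b)d$. If $d$ is large in terms of $b$ alone, then $m\ge \delta/(2b^2)$, and Theorem \ref{main} provides a Cayley graph $C(H,S)$ of degree $\delta$ and diameter $b-1$, where $|H|$ is even and at least $\delta^{b-1}/2$. Let
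\[ L=H\times\Z_m\qquad\mbox{and}\qquad G=(L\wr\Z_r)\times\Z_m^j . \]
Elements of $L\wr\Z_r$ are pairs $(f,y)$ with $f:\Z_r\to L$ and $y\in\Z_r$. For $g\in L$ let $[g,i]$ be the pair $(f,i)$ in which $f(0)=g$ and $f$ is trivial elsewhere. Right multiplication of any $(f,y)$ by $[g,i]$ replaces $f(y)$ by $f(y)g$ and $y$ by $y+i$. Let $T\subseteq G$ consist of
\begin{itemize}
\item the elements $[(s,0),0]$ for $s\in S$;
\item the elements $[(1,z),i]$ for $z\in\Z_m$ and $-2\le i\le 2$, and their inverses; and
\item the elements of $\Z_m^j$ with exactly one non-zero coordinate.
\end{itemize}
This set is inverse-closed, and $|T|\le\delta+(10+j)m\le d$.
\smallskip

Consider $(f,t)\in L\wr\Z_r$ with $0\le t<r$. List the $r$ integers in $[t-r+1,t]$ as $y_0,\ldots,y_{r-1}$ in the following way: first the even non-positive ones in decreasing order, then the odd negative ones in increasing order, and then $1,\ldots,t$. Put $y_r=t$. We have $y_0=0$ and $|y_{i+1}-y_i|\le 2$ for all $i$, and $y_0,\ldots,y_{r-1}$ represent each element of $\Z_r$ once. Start from the identity. At position $y_i$, use at most $b-1$ generators of the first kind to produce the $H$-component of $f(y_i)$. Then use one generator of the second kind to produce its $\Z_m$-component and move to $y_{i+1}$. This expresses $(f,t)$ by at most $rb$ generators, and at most $j$ more give any element of $\Z_m^j$. So every element of $G$ is a product of at most $k$ elements of $T$.
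\smallskip

The order of $G$ satisfies
\[ |G|\ge(|H|m)^rm^j\ge \delta^k(4b^2)^{-(r+j)}\ge\big(\delta(4b^2)^{-2/b}\big)^k\ge((1-\varepsilon)d)^k , \]
and it exceeds $d$ when $d$ is large in terms of $b$. An involution of $H$ placed in coordinate $1\in\Z_r$ is an involution of $G$ outside $T$. The result follows from Lemma \ref{pad}. \ebox

Since $M(d,k)\le(d+1)^k$, we obtain:

\begin{cor}
As $d\to\infty$ we have $Cay(d,k)^{1/k}/d\to 1$, uniformly in $k\ge 2$. \hfill $\Box$
\end{cor}

\section{Remarks}

Theorem \ref{main} also settles two related asymptotic problems. A Cayley graph of degree $d$ is a Cayley digraph of out-degree $d$, so Cayley digraphs asymptotically attain the directed Moore bound $1+d+\ldots+d^k$ for every $k$. For the bipartite problem we use the doubling that appears in \cite[Section 4]{CK}. Let $k\ge 3$ and let $C(G,S)$ be a graph from Theorem \ref{main} of degree $d-1$ and diameter $k-1$. For $T=S\cup\{1\}$ we have $T^{k-1}=T^k=G$. Hence $C(G\times\Z_2,T\times\{1\})$ is bipartite, of degree $d$, diameter at most $k$ and order $(2-o(1))d^{k-1}$. This is asymptotic to the bipartite Moore bound $2\sum_{i=0}^{k-1}(d-1)^i$.
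\smallskip

We do not claim that our error terms are optimal. For $k=2,3$ and the special degrees considered in \cite{SS,BSS}, the error term $O(d^{k-1/2})$ obtained there remains smaller than those of Theorem \ref{small}, which hold for all large degrees. We do not know whether $Cay(d,k)\ge d^k-O(d^{k-c})$ holds with some $c>0$ independent of $k$.
\smallskip

Finally, Theorem \ref{uniform} determines only the $k$-th root of $Cay(d,k)$ asymptotically. Bermond and Bollob\'as \cite{BB} asked whether $n(d,k)/M(d,k)\to 1$ whenever both $d$ and $k$ tend to infinity. Our methods answer neither this question nor its analogue for Cayley graphs.

\end{document}
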